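\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem*{question}{Question}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bN}{\mathbb N}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Si}{\Sigma^{\infty}}

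\title{Loop spaces of every finite order that are not infinite loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a space that is an $n$-fold loop space for every $n$ but is not an infinite loop space, nor even a retract of one. It can be chosen arbitrarily highly connected, with all homotopy groups but one finitely generated. More generally, we show that the hierarchy of $\alpha$-fold loop spaces decreases strictly at every ordinal $\alpha$. For countable complexes the hierarchy stops exactly at $\omega_1$, and the infinite loop spaces form a complete analytic set. The examples are fibers of the second James--Hopf map composed with a map out of a stunted projective space.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Recognizing loop spaces}
A space represents the zeroth term of a cohomology theory precisely when it is an infinite loop space. Deciding which spaces have this property is therefore a basic task in homotopy theory; see \cite{Ada78} for its history.

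The recognition principles of Boardman--Vogt \cite{BV73} and May \cite{May72} turn this task into one about coherent multiplications. A connected space is an $n$-fold loop space if and only if it admits an $E_n$-structure, and it is an infinite loop space if and only if it admits an $E_\infty$-structure. Moreover, an $E_\infty$-structure amounts to a sequence of $E_n$-structures, each of which restricts to the previous one.

Suppose that we can produce an $E_n$-structure for each $n$ separately. We would then like to know whether the structures can be chosen compatibly. In terms of the underlying space, this asks the following.

\begin{question}
If a space is an $n$-fold loop space for every $n$, is it an infinite loop space?
\end{question}

\subsection*{From finite to infinite deloopings}
We do not know who first raised this question, and we know of no answer in the literature. The closest earlier results are of three kinds.

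\begin{enumerate}[leftmargin=0.6cm]
\item For spaces with finitely many non-trivial homotopy groups, the Freudenthal suspension theorem gives a positive answer; see Remark~\ref{rmk:postnikov}.
\item Kraines--Lada \cite{KL79} disproved the transfer conjecture. They showed that a space can carry the structure maps of an infinite loop space up to homotopy without these maps coming from an infinite loop structure. Noel \cite{Noe14} deduced a corresponding statement for $H_\infty$-ring spectra.
\item Adams \cite{Ada57} and Gray \cite{Gra66} found inequivalent spaces with the same $n$-type for all $n$. Adams--Walker \cite{AW64} found an essential map that is null on every skeleton. Such \emph{phantom maps} were studied systematically by Gray--McGibbon \cite{GM93}.
\end{enumerate}

The examples in (2) have the structure maps but lack coherence, whereas we need a space with any finite amount of coherence. The examples in (3) show that finite approximations need not determine an object. To answer the Question negatively, however, one has to exclude every infinite loop structure on a space, including those unrelated to the given finite deloopings.

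\subsection*{A hierarchy of loop spaces}
Our first result, proven as Theorem~\ref{thm:counter}, answers the Question in the negative.

\begin{theoremA}\label{A}
For every even integer $i\geq 2$, there is an $(i-1)$-connected space $X$ that is an $n$-fold loop space for every $n$ but is not a retract of an infinite loop space. The group $\pi_iX$ is infinite cyclic, $\pi_{2i}X$ is countable, and all other homotopy groups of $X$ are finite.
\end{theoremA}

One may try to repair the statement by asking for more, for instance that $X$ have a delooping which is itself an $n$-fold loop space for every $n$. This leads to a transfinite hierarchy. Let $\cL_0$ be the class of connected spaces, let $\cL_{\alpha+1}$ consist of the connected spaces equivalent to $\Omega Y$ for some $Y\in\cL_\alpha$, and take intersections at limit ordinals. We call the members of $\cL_\alpha$ the \emph{$\alpha$-fold loop spaces}. The connected infinite loop spaces are the spaces that lie in every $\cL_\alpha$. Theorem~\ref{thm:hierarchy} shows that no single stage suffices.

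\begin{theoremA}\label{B}
For every ordinal $\alpha$ and every integer $c\geq 1$, there is a $c$-connected space that is an $\alpha$-fold loop space but neither an $(\alpha+1)$-fold loop space nor a retract of an infinite loop space. Its homotopy groups have cardinality at most $\max(\aleph_0,|\alpha|)$.
\end{theoremA}

For countable complexes we determine where the hierarchy stops and how complicated the recognition problem is. The following combines Theorems~\ref{thm:omega1} and~\ref{thm:analytic}.

\begin{theoremA}\label{C}
A connected countable complex is an infinite loop space if and only if it is an $\alpha$-fold loop space for every countable ordinal $\alpha$, and no countable ordinal suffices on its own. Among connected countable complexes, the infinite loop spaces form a complete analytic set.
\end{theoremA}

We add some comments on the scope of these results.

\begin{enumerate}[leftmargin=0.6cm]
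\item Every Postnikov section of the space in Theorem~\ref{A} is an infinite loop space. Hence no single section obstructs an infinite delooping.
\item A complete analytic set is not Borel. So no countable list of Borel conditions on a countable complex characterizes the infinite loop spaces.
\item The same construction gives ring spectra whose multiplication refines to an $E_n$-structure for every $n$ but not to an $H_\infty$-structure; see Corollary~\ref{cor:rings}.
\item The group $\pi_{2i}X$ in Theorem~\ref{A} is not finitely generated, and our argument needs this. We make no claim about spaces of finite type.
\end{enumerate}

\subsection*{Applying phantom maps}
The second James--Hopf map sends $QS^i$ to $Q(\Sigma^i\RP^\infty_i)$. We compose it with a stable map $\nu$ out of $\Sigma^i\RP^\infty_i$ and take the fiber. By Kuhn's description of how James--Hopf maps behave under looping \cite{Kuh82}, the fiber can be delooped $n$ times whenever $\nu$ vanishes on the first $n$ cells.

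On the other hand, any infinite loop structure on the fiber extends its bottom class over $QS^i$. This forces $\nu$ to vanish after precomposition with a self-map of odd degree on the bottom cell. It then remains to choose a suitable phantom map $\nu$. We detect our phantom maps through the infinite orbit of a cohomology class under the Steenrod algebra, an idea due to Gray--McGibbon \cite{GM93}. For Theorems~\ref{B} and~\ref{C} we use a version of their universal phantom map indexed by an arbitrary tree.

\subsection*{Notations and conventions}
Spaces are pointed and have the homotopy type of CW complexes. Fibers and cofibers are homotopy fibers and cofibers, and retracts are taken in the homotopy category. For simply connected spaces it is immaterial whether a retraction is pointed. We write:
\begin{itemize}[leftmargin=0.6cm]
\item $Q=\Omega^\infty\Si$, and $D_rZ=(E\Sigma_r)_+\wedge_{\Sigma_r}Z^{\wedge r}$ for the $r$-th extended power of $Z$,
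\item $H_*$ and $H^*$ for reduced homology and cohomology, with coefficients in $\bF_2$ unless others are indicated,
\item $\Sq^k_*\colon H_{d+k}\to H_d$ for the natural operation dual to $\Sq^k$.
\end{itemize}
A \emph{delooping} of $X$ is a connected space $Y$ with $X\simeq\Omega Y$. Throughout, $i\geq 2$ is a fixed even integer.

\section{Iterated loop spaces and James--Hopf maps}

This section contains the background that we need. The basic properties of the classes $\cL_\alpha$ are in \S\ref{sub:hier}. We fix notation for stunted projective spaces in \S\ref{sub:proj}, and we recall their relation to $QS^i$ in \S\ref{sub:JH}.

\subsection{Loop spaces of transfinite order}\label{sub:hier}

\begin{defn}
Let $\cL_0$ be the class of connected spaces. For an ordinal $\alpha$, let $\cL_{\alpha+1}$ be the class of connected spaces that have a delooping in $\cL_\alpha$. For a limit ordinal $\alpha$, let $\cL_\alpha=\bigcap_{\beta<\alpha}\cL_\beta$.
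\end{defn}

\begin{lemma}\label{lem:basic}
The classes $\cL_\alpha$ have the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=0.9cm]
\item If $\beta\leq\alpha$, then $\cL_\alpha\subseteq\cL_\beta$.
\item For finite $n$, the class $\cL_n$ consists of the connected $n$-fold loop spaces.
\item A connected space is an infinite loop space if and only if it lies in every $\cL_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i) by induction on $\alpha$. Only the step $\cL_{\alpha+1}\subseteq\cL_\alpha$ for $\alpha>0$ needs an argument. For $\beta<\alpha$, the inclusion $\cL_\alpha\subseteq\cL_\beta$ gives $\cL_{\alpha+1}\subseteq\cL_{\beta+1}$. If $\alpha$ is a successor, we take $\beta+1=\alpha$. If $\alpha$ is a limit, we use $\cL_{\beta+1}\subseteq\cL_\beta$ for all $\beta<\alpha$.

For (ii), suppose that $X\simeq\Omega^nZ$ is connected. We may replace $Z$ by its $n$-connected cover, and then $\Omega^kZ$ is connected for all $k\leq n$. So $X\in\cL_n$. The converse is clear.

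For (iii), a connected infinite loop space has a delooping that is again an infinite loop space, so it lies in every $\cL_\alpha$ by induction. Conversely, let $X$ lie in every $\cL_\alpha$. The deloopings of $X$ all have the same homotopy groups, so they form a set up to equivalence. By (i), one of them lies in every $\cL_\alpha$. Iterating this choice produces an $\Omega$-spectrum with zeroth space $X$.
\end{proof}

\begin{rmk}\label{rmk:postnikov}
If $X\in\cL_\omega$, then each Postnikov section $\tau_{\leq k}X$ is an infinite loop space. Indeed, write $X\simeq\Omega^nY$ with $Y$ being $n$-connected and $n>k$. The map $Y\to QY$ is $(2n+1)$-connected, so $\tau_{\leq k}X\simeq\tau_{\leq k}\Omega^nQY$.
\end{rmk}

\subsection{Stunted projective spaces}\label{sub:proj}

\begin{notation}
For $m\geq 1$ and $\ell\geq m-1$, we write $P_m=\RP^\infty/\RP^{m-1}$ and $P_m^\ell=\RP^\ell/\RP^{m-1}$. In particular, $P_m^{m-1}$ is a point. For $n\geq0$, we set
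\[ E_n=\Si\Sigma^iP_{i+n}, \]
and we denote by $q\colon E_n\to E_{n+1}$ the map that collapses the bottom cell.
\end{notation}

The cohomology of $E_n$ has a basis of classes $a_k\in H^{i+k}(E_n)$ for $k\geq i+n$. Here $a_k$ is the suspension of the $k$-th power of the generator of $H^1(\RP^\infty)$. We have $q^*a_k=a_k$. If $e_k\in H_{i+k}(E_0)$ denotes the class dual to $a_k$, then
\begin{equation}\label{eq:sq}
\Sq^ka_k=a_{2k}\qquad\text{and}\qquad \Sq^k_*e_{2k}=e_k\qquad\text{for all }k\geq i.
\end{equation}
Since $i$ is even, the $(i+1)$-cell of $P_i$ is attached with degree $0$. Hence $H_{2i}(E_0;\bZ)\cong\bZ$.

\begin{defn}
A map $h\colon E_0\to E_0$ is \emph{odd} if $h_*e_i=e_i$, or equivalently if $h^*a_i=a_i$.
\end{defn}

\subsection{James--Hopf maps}\label{sub:JH}

For a space $Z$, let $\varepsilon\colon\Sigma QZ\to Q\Sigma Z$ be adjoint to the equivalence $QZ\simeq\Omega Q\Sigma Z$. Let $\Delta\colon\Sigma D_2Z\to D_2\Sigma Z$ be induced by the diagonal of the suspension coordinate. We use the following theorem, in which the splitting is due to Snaith \cite{Sna74}; see also \cite{CMT78}. For the compatibility with suspension, see Kuhn \cite{Kuh82}.

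\begin{thm}\label{thm:snaith}
For connected $Z$, there are natural maps $j_r\colon\Si QZ\to\Si D_rZ$, for $r\geq1$, which induce an equivalence $\Si QZ\simeq\bigvee_{r\geq1}\Si D_rZ$. Moreover, there is a homotopy
\[ j_2\circ\varepsilon\simeq\Delta\circ\Sigma j_2\colon\ \Si\Sigma QZ\longrightarrow\Si D_2\Sigma Z. \]
\end{thm}

\begin{rmk}\label{rmk:thom}
Let $L$ be the tautological line bundle on $\RP^\infty$. The space $D_2S^m$ is the Thom space of $\mathbb R^m\oplus L^{\oplus m}$, so $D_2S^m\cong\Sigma^mP_m$. The map $\Delta$ is induced by the inclusion $L^{\oplus m}\subseteq L^{\oplus(m+1)}$, and it corresponds up to homotopy to the suspended collapse map $\Sigma^{m+1}P_m\to\Sigma^{m+1}P_{m+1}$. See for instance \cite{Mil74} or \cite[Chapter V]{BMMS86}.
\end{rmk}

\begin{notation}
For $n\geq0$, we set $K_n=\Sigma^{-n}\Si QS^{i+n}$. By Theorem~\ref{thm:snaith} and Remark~\ref{rmk:thom}, the maps $\varepsilon$ and $j_2$ desuspend to maps $\varepsilon\colon K_n\to K_{n+1}$ and $j\colon K_n\to E_n$ with
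\begin{equation}\label{eq:compat}
j\circ\varepsilon\simeq q\circ j\colon\ K_n\longrightarrow E_{n+1}.
\end{equation}
\end{notation}

\begin{lemma}\label{lem:degree}
The map $j\colon K_0\to E_0$ has a section and induces an isomorphism on $H_{2i}$. Moreover, if $g\colon QS^i\to QS^i$ induces the identity on $\pi_i$, then it induces the identity on $H_{2i}$.
\end{lemma}

\begin{proof}
The section is the inclusion of the summand $\Si D_2S^i$. The other summands are $S^i$ and the spaces $D_rS^i$ for $r\geq3$, which are $(3i-1)$-connected. They have no integral homology in degrees $2i-1$ and $2i$. So $j$ is an isomorphism on $H_{2i}$, and
\[ H_{2i}(QS^i;\bZ)\cong\bZ,\qquad H_{2i}(QS^i)\cong H_{2i}(QS^i;\bZ)\otimes\bF_2. \]
Let $g$ act on $H_{2i}(QS^i;\bZ)$ as multiplication by $d$. The rationalization of $QS^i$ is $K(\bQ,i)$. Since $i$ is even, $H^{2i}(QS^i;\bQ)$ is spanned by $u^2$, where $u$ is the fundamental class. As $g^*u=u$, we get $d=1$.
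\end{proof}

\section{Fibers of James--Hopf maps}

In this section we attach a space $X(\nu)$ to a map of spectra $\nu$ out of $E_n$. In \S\ref{sub:deloop} we show that factorizations of $\nu$ yield deloopings of $X(\nu)$. In \S\ref{sub:obstr} we derive a condition on $\nu$ that is necessary for the existence of any infinite loop structure.

\subsection{Constructing deloopings}\label{sub:deloop}

Let $N$ be a spectrum with $\pi_kN=0$ for all $k<2i$.

\begin{constr}\label{constr:X}
Let $n\geq0$ and let $\nu\colon E_n\to N$ be a map. The composite $\nu j\colon K_n\to N$ is adjoint to a map of spaces $\kappa(\nu)$. We define $X(\nu)$ by the fiber sequence
\[ X(\nu)\xrightarrow{\ p\ }QS^{i+n}\xrightarrow{\ \kappa(\nu)\ }\Omega^\infty\Sigma^nN. \]
\end{constr}

\begin{rmk}\label{rmk:conn}
The space $\Omega^\infty\Sigma^nN$ is $(2i+n-1)$-connected and $i\geq2$. Hence $X(\nu)$ is $(i+n-1)$-connected, and $p$ induces an isomorphism $\pi_{i+n}X(\nu)\cong\pi_{i+n}QS^{i+n}\cong\bZ$.
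\end{rmk}

\begin{prop}\label{prop:deloop}
Let $\nu\colon E_n\to N$ and $\nu'\colon E_{n+1}\to N$ be maps with $\nu\simeq\nu'q$. Then there is an equivalence $X(\nu)\simeq\Omega X(\nu')$ over the equivalence $QS^{i+n}\simeq\Omega QS^{i+n+1}$.
\end{prop}

\begin{proof}
Under the identification $QS^{i+n}\simeq\Omega QS^{i+n+1}$, the map $\Omega\kappa(\nu')$ is adjoint to the composite
\[ \Sigma QS^{i+n}\xrightarrow{\ \varepsilon\ }QS^{i+n+1}\xrightarrow{\ \kappa(\nu')\ }\Omega^\infty\Sigma^{n+1}N. \]
It therefore corresponds to the map of spectra $\nu'j\varepsilon\colon K_n\to N$. By \eqref{eq:compat}, we have $\nu'j\varepsilon\simeq\nu'qj\simeq\nu j$. So $\Omega\kappa(\nu')\simeq\kappa(\nu)$, and we conclude by taking fibers.
\end{proof}

\subsection{Obstructing infinite deloopings}\label{sub:obstr}

We now take $n=0$ and fix a map $\nu\colon E_0\to N$.

\begin{lemma}\label{lem:stable}
Suppose that there is a map $\varphi\colon E_0\to\Si X(\nu)$ such that $p_*\varphi_*e_i\neq0$ in $H_{2i}(QS^i)$. Then $\nu h\simeq0$ for some odd map $h\colon E_0\to E_0$.
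\end{lemma}

\begin{proof}
Set $h=j\circ\Si p\circ\varphi$. This map is odd because $j$ is an isomorphism on $H_{2i}$, by Lemma~\ref{lem:degree}. The composite $\nu\circ j\circ\Si p$ is adjoint to $\kappa(\nu)\circ p$, which is null. Hence $\nu h\simeq0$.
\end{proof}

The next result is what allows us to exclude all infinite loop structures at once. Its proof makes no use of the deloopings from Proposition~\ref{prop:deloop}.

\begin{prop}\label{prop:obstr}
If $X(\nu)$ is a retract of an infinite loop space, then $\nu h\simeq0$ for some odd map $h\colon E_0\to E_0$.
\end{prop}

\begin{proof}
Let $X(\nu)\to Z\xrightarrow{r}X(\nu)$ be a retraction, with $Z$ an infinite loop space. By Remark~\ref{rmk:conn}, the unit $S^i\to QS^i$ lifts to a map $x\colon S^i\to X(\nu)$. The composite $S^i\to X(\nu)\to Z$ extends to an infinite loop map $QS^i\to Z$. Composing with $r$ gives a map $G\colon QS^i\to X(\nu)$ whose restriction to $S^i$ is homotopic to $x$.

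The self-map $pG$ of $QS^i$ induces the identity on $\pi_i$, and hence on $H_{2i}$ by Lemma~\ref{lem:degree}. Let $s\colon E_0\to\Si QS^i$ be a section of $j$, and set $\varphi=\Si G\circ s$. Then $p_*\varphi_*e_i=s_*e_i\neq0$, so Lemma~\ref{lem:stable} applies.
\end{proof}

\section{A counterexample with one infinitely generated homotopy group}

This section proves Theorem~\ref{A}. We build a phantom map out of $E_0$ in \S\ref{sub:phantom}, and we apply the results of the previous section to it in \S\ref{sub:counter}.

\subsection{A phantom map}\label{sub:phantom}

\begin{notation}
For $k\geq1$, we write
\[ \theta_k=\Sq^{2^{k-1}i}\cdots\Sq^{2i}\,\Sq^{i}. \]
This is a stable operation of degree $(2^k-1)i$, and \eqref{eq:sq} gives $\theta_ka_i=a_{2^ki}$. We also write $V=\bigoplus_{k\geq1}\bF_2$, with coordinate functions $\lambda_k\colon V\to\bF_2$.
\end{notation}

\begin{constr}\label{constr:nu}
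We define a spectrum $N$ by the cofiber sequence
\[ \Sigma^{2i}HV\xrightarrow{\ \Theta\ }W=\prod_{k\geq1}\Sigma^{i+2^ki}H\bF_2\xrightarrow{\ \gamma\ }N, \]
where the $k$-th component of $\Theta$ is $\theta_k\circ\lambda_k$. The non-trivial homotopy groups of $N$ are
\[ \pi_{2i+1}N\cong V\qquad\text{and}\qquad\pi_{i+2^ki}N\cong\bF_2\quad\text{for }k\geq1. \]
Let $w\colon E_0\to W$ be the map with components $a_{2^ki}$, and set $\nu=\gamma w\colon E_0\to N$.
\end{constr}

\begin{rmk}\label{rmk:exact}
We have $[E_0,\Sigma^{2i}HV]\cong V$ and $[E_0,W]\cong\prod_{k\geq1}\bF_2\{a_{2^ki}\}$. Under these identifications, $\Theta$ sends $v\in V$ to the sequence $(\lambda_k(v)\,a_{2^ki})_{k\geq 1}$. By exactness, a map $w'\colon E_0\to W$ satisfies $\gamma w'\simeq0$ if and only if all but finitely many of its components vanish.
\end{rmk}

\begin{lemma}\label{lem:factor}
For every $n\geq0$, the map $\nu$ factors through $q^n\colon E_0\to E_n$.
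\end{lemma}

\begin{proof}
Let $w_n\colon E_n\to W$ be the map whose $k$-th component is $a_{2^ki}$ if $2^ki\geq i+n$, and is $0$ otherwise. Then $w-w_nq^n$ has only finitely many non-zero components. By Remark~\ref{rmk:exact}, we get $\nu=\gamma w\simeq\gamma w_nq^n$.
\end{proof}

\begin{lemma}\label{lem:essential}
For every odd map $h\colon E_0\to E_0$, the composite $\nu h$ is essential.
\end{lemma}

\begin{proof}
The $k$-th component of $wh$ is $h^*\theta_ka_i=\theta_kh^*a_i=a_{2^ki}$, which is non-zero for every $k$. The claim follows from Remark~\ref{rmk:exact}.
\end{proof}

\subsection{The counterexample}\label{sub:counter}

\begin{thm}\label{thm:counter}
Let $\nu$ be the map from Construction~\ref{constr:nu}. The space $X=X(\nu)$ is $(i-1)$-connected and is an $n$-fold loop space for every $n$, but it is not a retract of an infinite loop space. Moreover, $\pi_iX\cong\bZ$, the group $\pi_{2i}X$ is countable, and $\pi_kX$ is finite for $k\neq i,2i$.
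\end{thm}

\begin{proof}
Fix $n$. By Lemma~\ref{lem:factor}, we have $\nu\simeq\nu_nq^n$ for some $\nu_n\colon E_n\to N$. Applying Proposition~\ref{prop:deloop} $n$ times gives $X\simeq\Omega^nX(\nu_n)$. By Proposition~\ref{prop:obstr} and Lemma~\ref{lem:essential}, the space $X$ is not a retract of an infinite loop space.

The connectivity of $X$ and the group $\pi_iX$ are given by Remark~\ref{rmk:conn}. For the remaining groups, consider the exact sequence
\[ \pi_{k+1}N\longrightarrow\pi_kX\longrightarrow\pi_kQS^i. \]
The group on the right is finite for $k\neq i$. The group on the left is finite for $k\neq2i$, and it is the countable group $V$ for $k=2i$.
\end{proof}

\section{Deloopings indexed by trees}

We now construct a space whose deloopings follow the nodes of a given tree. The construction and its main property are in \S\ref{sub:tree}. We deduce Theorem~\ref{B} in \S\ref{sub:strict} and Theorem~\ref{C} in \S\ref{sub:countable}. An application to ring spectra is given in \S\ref{sub:rings}.

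\subsection{The space of a tree}\label{sub:tree}

By a \emph{tree} we mean a non-empty set $T$ of finite sequences that is closed under taking initial segments. Its \emph{root} is the empty sequence $\varnothing$. We write $|t|$ for the length of a node $t$, and $T_n$ for the set of nodes of length $n$. A \emph{child} of $t$ is a node of length $|t|+1$ extending $t$. An \emph{infinite branch} is an infinite sequence of nodes that starts at the root and in which each node is a child of the previous one.

\begin{constr}\label{constr:tree}
Let $T$ be a tree, ordered by extension. We set
\[ R_T=\operatorname*{colim}_{t\in T}\,P_i^{\,i+|t|-1}, \]
where the transition maps are the inclusions of skeleta. Thus $R_T$ is a pointed CW complex with one cell of dimension $i+|t|-1$ for each node $t\neq\varnothing$. The cells of $t$ and of its initial segments form a copy of $P_i^{\,i+|t|-1}$.

The inclusions of skeleta assemble into a map $R_T\to P_i$. Let $C_T$ be its reduced mapping cone, and set $N_T=\Si\Sigma^iC_T$. Then $\pi_kN_T=0$ for $k<2i$.

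For $t\in T_n$, the mapping cone of $P_i^{\,i+n-1}\to P_i$ is a subcomplex $C_t$ of $C_T$. Collapsing the cone gives an equivalence $C_t\simeq P_{i+n}$, and so we obtain a map
\[ \nu_t\colon E_n\longrightarrow N_T. \]
We write $Y_t=X(\nu_t)$ and $X_T=Y_\varnothing$.
\end{constr}

\begin{rmk}
Suppose that $T$ is the union, along the root, of one path of each finite length. Then $R_T$ is the wedge of the skeleta of $P_i$, and $P_i\to C_T$ is the universal phantom map of Gray--McGibbon \cite{GM93}.
\end{rmk}

\begin{lemma}\label{lem:child}
If $t'$ is a child of $t$, then $Y_t\simeq\Omega Y_{t'}$.
\end{lemma}

\begin{proof}
The inclusion $C_t\subseteq C_{t'}$ corresponds to the collapse map $P_{i+|t|}\to P_{i+|t|+1}$. Hence $\nu_t\simeq\nu_{t'}q$, and Proposition~\ref{prop:deloop} applies.
\end{proof}

\begin{lemma}\label{lem:branch}
If $\nu_\varnothing h\simeq0$ for some odd map $h\colon E_0\to E_0$, then $T$ has an infinite branch.
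\end{lemma}

\begin{proof}
Write $F=\Si\Sigma^iR_T$. We have a cofiber sequence
\[ F\longrightarrow E_0\xrightarrow{\ \nu_\varnothing\ }N_T, \]
so $h$ lifts to a map $\tilde h\colon E_0\to F$.

Every cell of $R_T$ lies in a subcomplex that is a stunted projective space, so the cellular differentials of $R_T$ vanish modulo $2$. Hence, for $k\geq i$, the vector space $H_{i+k}(F)$ has a basis of classes $[t]$ indexed by $t\in T_{k-i+1}$.

Let $t\in T_{2k-i+1}$. The class $[t]$ is the image of the top class of the corresponding copy of $P_i^{2k}$. By \eqref{eq:sq} and naturality, we get
\begin{equation}\label{eq:restrict}
\Sq^k_*[t]=[\bar t\,],
\end{equation}
where $\bar t$ is the initial segment of $t$ of length $k-i+1$.

For $m\geq0$, set $v_m=\tilde h_*(e_{2^mi})$. This is a finite sum of classes $[t]$ with $|t|=2^mi-i+1$. We have $v_0\neq0$, because its image in $H_{2i}(E_0)$ is $h_*e_i=e_i$. By \eqref{eq:sq}, we also have
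\[ \Sq^{2^mi}_*v_{m+1}=v_m. \]
It follows from \eqref{eq:restrict} that every node occurring in $v_m$ is a proper initial segment of a node occurring in $v_{m+1}$. Starting from a node of $v_0$, we obtain an infinite strictly increasing sequence of nodes. Their initial segments form an infinite branch.
\end{proof}

\begin{thm}\label{thm:tree}
For a tree $T$, the following are equivalent:
\begin{enumerate}[label=(\roman*),leftmargin=0.9cm]
\item the tree $T$ has an infinite branch,
\item the space $X_T$ is an infinite loop space,
\item the space $X_T$ is a retract of an infinite loop space.
\end{enumerate}
\end{thm}

\begin{proof}
If $t_0,t_1,\ldots$ is an infinite branch, then the spaces $Y_{t_n}$ form an $\Omega$-spectrum with zeroth space $X_T$, by Lemma~\ref{lem:child}. So (i) implies (ii). It is clear that (ii) implies (iii). Finally, (iii) implies (i) by Proposition~\ref{prop:obstr} and Lemma~\ref{lem:branch}.
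\end{proof}

\subsection{Strictness of the hierarchy}\label{sub:strict}

If $T$ has no infinite branch, then the \emph{rank} of a node is defined recursively by
\[ \rho(t)=\sup\{\rho(t')+1\mid t'\text{ is a child of }t\}. \]

\begin{lemma}\label{lem:rank}
If $T$ has no infinite branch, then $Y_t\in\cL_{\rho(t)}$ for every $t\in T$.
\end{lemma}

\begin{proof}
We use induction on $\rho(t)$. The space $Y_t$ is connected by Remark~\ref{rmk:conn}, which settles the case $\rho(t)=0$. For each child $t'$ of $t$, Lemma~\ref{lem:child} and the induction hypothesis give $Y_t\in\cL_{\rho(t')+1}$. If $\rho(t)$ is a successor, then it equals one of the ordinals $\rho(t')+1$. If it is a limit, then these ordinals are cofinal in it, and we conclude by Lemma~\ref{lem:basic}(i).
\end{proof}

\begin{thm}\label{thm:hierarchy}
Let $\alpha$ be an ordinal and let $c\geq1$. There is a $c$-connected space in $\cL_\alpha\setminus\cL_{\alpha+1}$ that is not a retract of an infinite loop space and whose homotopy groups have cardinality at most $\max(\aleph_0,|\alpha|)$.
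\end{thm}

\begin{proof}
Write $\mu=\max(\aleph_0,|\alpha|)$. Let $\cC$ be the class of $c$-connected spaces that have homotopy groups of cardinality at most $\mu$ and are not retracts of infinite loop spaces. If $Y$ is a retract of an infinite loop space, then so is $\Omega Y$. Hence every delooping of a member of $\cC$ is again in $\cC$.

We first check that $\cC\cap\cL_\alpha$ is non-empty. Choose $i>c$, and let $T$ be the tree of finite strictly decreasing sequences of ordinals less than $\alpha$. It has no infinite branch, it has at most $\mu$ nodes, and its root has rank $\alpha$. The spectrum $N_T$ has at most $\mu$ cells, so the homotopy groups of $X_T$ have cardinality at most $\mu$. By Theorem~\ref{thm:tree} and Lemma~\ref{lem:rank}, we get $X_T\in\cC\cap\cL_\alpha$.

Now suppose that $\cC\cap\cL_\alpha\subseteq\cL_{\alpha+1}$. Then every member of $\cC\cap\cL_\alpha$ has a delooping in $\cC\cap\cL_\alpha$. Starting from $X_T$ and iterating, we obtain an $\Omega$-spectrum with zeroth space $X_T$. This contradicts $X_T\in\cC$.
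\end{proof}

\subsection{Countable complexes}\label{sub:countable}

Let $\cK$ be the set of pointed connected Kan complexes whose simplices in each degree form a subset of $\bN$. We regard it as a standard Borel space of countable structures in the usual way. Every connected space with countable homotopy groups has a model in $\cK$, for instance a minimal Kan complex.

An analytic set is \emph{complete} if every analytic subset of a standard Borel space is its preimage under a Borel map. Such a set is not Borel. We use two classical facts from descriptive set theory.

\begin{thm}[{\cite[Theorems 27.1 and 31.1]{Kec95}}]\label{thm:dst}
The following hold.
\begin{enumerate}[label=(\roman*),leftmargin=0.9cm]
\item In the space of trees $T\subseteq\bN^{<\omega}$, the trees with an infinite branch form a complete analytic set.
\item A well-founded analytic relation on a standard Borel space has countable rank.
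\end{enumerate}
\end{thm}

\begin{notation}
For $X,Y\in\cK$, we write $Y\prec X$ if there is a pointed simplicial map $X\to\Omega Y$ that is a weak equivalence. Here $\Omega Y$ is the simplicial set of pointed maps from $\Delta^1/\partial\Delta^1$ to $Y$. Thus $Y\prec X$ holds exactly when $Y$ is a delooping of $X$.
\end{notation}

\begin{rmk}\label{rmk:analytic}
The relation $\prec$ is analytic. Indeed, the simplices of $\Omega Y$ are finite tuples of simplices of $Y$, so a map $X\to\Omega Y$ is coded by a point of a Polish space. The condition that it be simplicial and induce bijections on the combinatorial homotopy groups of these Kan complexes only quantifies over simplices. It is therefore Borel.
\end{rmk}

\begin{thm}\label{thm:omega1}
A connected countable complex is an infinite loop space if and only if it lies in $\cL_{\omega_1}$. The ordinal $\omega_1$ is the least one with this property.
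\end{thm}

\begin{proof}
Infinite loop spaces lie in $\cL_{\omega_1}$ by Lemma~\ref{lem:basic}. Conversely, suppose that $X\in\cK$ is not an infinite loop space. Let $A\subseteq\cK$ consist of $X$ and of all $Y$ for which there is a finite chain $Y\prec\cdots\prec X$. By Remark~\ref{rmk:analytic}, the set $A$ is analytic, and so is the restriction of $\prec$ to $A$. This restriction is well-founded, since an infinite descending chain would produce an $\Omega$-spectrum with zeroth space $X$. By Theorem~\ref{thm:dst}(ii), its rank function $\sigma$ takes countable values.

We show by induction on $\alpha$ that $\sigma(Y)\geq\alpha$ for all $Y\in A\cap\cL_\alpha$. The cases of $0$ and of limit ordinals are immediate. If $Y\in A\cap\cL_{\alpha+1}$, then $Y$ has a delooping $Z\in\cL_\alpha$. It has countable homotopy groups, so we may take $Z\in\cK$. Then $Z\prec Y$ and $Z\in A$, whence $\sigma(Y)>\sigma(Z)\geq\alpha$.

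It follows that $X\notin\cL_{\sigma(X)+1}$, and so $X\notin\cL_{\omega_1}$. The last assertion follows from Theorem~\ref{thm:hierarchy} applied to countable ordinals.
\end{proof}

To determine the complexity of the recognition problem, we need models of the spaces $X_T$ that vary in a Borel fashion with $T$. We obtain them by restricting a single homotopy colimit.

\begin{lemma}\label{lem:borel}
There is a Borel map from the space of trees $T\subseteq\bN^{<\omega}$ to $\cK$ that sends each $T$ to a model of $X_T$.
\end{lemma}

\begin{proof}
An inclusion of trees $S\subseteq T$ induces an inclusion $C_S\subseteq C_T$ under $P_i$. Fix a map $QS^i\to Q\Sigma^iP_i$ adjoint to $j$, and realize $X_T$ as the standard homotopy fiber of the composite
\[ QS^i\longrightarrow Q\Sigma^iP_i\longrightarrow Q\Sigma^iC_T. \]
Then $T\mapsto X_T$ is a functor. Both $Q$ and homotopy fibers commute with filtered homotopy colimits. So $X_T$ is the homotopy colimit of the spaces $X_S$, where $S$ ranges over the finite subtrees of $T$.

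Let $\cP$ be the countable poset of finite trees $S\subseteq\bN^{<\omega}$. Each $X_S$ is connected and has countable homotopy groups. Hence the functor $S\mapsto\operatorname{Sing}X_S$ on $\cP$ has a subfunctor $\Phi$ of countable pointed Kan complexes whose inclusion is an objectwise weak equivalence. To build it, start from the base points and repeat the following step $\omega$ times. Adjoin countably many simplices in order to fill horns, represent all homotopy classes, and witness all homotopies between the spheres present so far; then close under the transition maps.

Let $M$ be the Bousfield--Kan homotopy colimit of $\Phi$ \cite[Chapter XII]{BK72}. It is a countable simplicial set whose $k$-simplices are the pairs consisting of a chain $S_0\subseteq\cdots\subseteq S_k$ in $\cP$ and a $k$-simplex of $\Phi(S_0)$. For a tree $T$, let $M_T\subseteq M$ consist of the simplices with $S_k\subseteq T$. This is the homotopy colimit of $\Phi$ over the finite subtrees of $T$, so it is a model of $X_T$. We point it at the base point of $\Phi(\{\varnothing\})$.

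Now $\Ex^\infty M_T$ is a Kan subcomplex of the fixed countable simplicial set $\Ex^\infty M$. A simplex of $\Ex^\infty M$ involves only finitely many simplices of $M$. Whether it belongs to $\Ex^\infty M_T$ therefore depends on only finitely many nodes of $T$. After enumerating the simplices of $\Ex^\infty M$, the assignment $T\mapsto\Ex^\infty M_T$ is the required Borel map.
\end{proof}

\begin{thm}\label{thm:analytic}
The set of infinite loop spaces in $\cK$ is complete analytic.
\end{thm}

\begin{proof}
A complex $X\in\cK$ is an infinite loop space if and only if there is a sequence $\cdots\prec Y_2\prec Y_1\prec X$ in $\cK$. By Remark~\ref{rmk:analytic}, the set is analytic. By Theorem~\ref{thm:tree}, its preimage under the Borel map of Lemma~\ref{lem:borel} is the set of trees with an infinite branch. The latter is complete by Theorem~\ref{thm:dst}(i).
\end{proof}

\subsection{Ring spectra}\label{sub:rings}

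The obstruction in Lemma~\ref{lem:stable} is stable, so it applies to suspension spectra as well. In the next statement, $E_m$ and $E_n$ refer to the little cubes operads, and $H_\infty$-structures are those of \cite{BMMS86}.

\begin{cor}\label{cor:rings}
For every $m\geq1$, there is a connective $E_m$-ring spectrum $R$ whose $E_m$-structure extends to an $E_n$-structure for every $n\geq m$, but whose multiplication does not refine to an $H_\infty$-structure.
\end{cor}

\begin{proof}
Let $T$ be a tree with no infinite branch, with nodes of every length, and with exactly one node $t$ of length $m$. For example, attach one path of each finite length to the end of a path of length $m$. Then $X_T\simeq\Omega^mY_t$, so $R=\Sigma^\infty_+X_T$ is an $E_m$-ring spectrum. For $n\geq m$, any node $t'$ of length $n$ extends $t$, and $Y_t\simeq\Omega^{n-m}Y_{t'}$ by Lemma~\ref{lem:child}. Hence the structure extends to an $E_n$-structure. By Proposition~\ref{prop:deloop}, the map $p\colon X_T\to QS^i$ is a loop map.

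Suppose that the multiplication of $R$ refines to an $H_\infty$-structure, with structure map $\xi\colon D_2R\to R$. Let $x\in\pi_iR$ come from a generator of $\pi_iX_T$, and consider the composite
\[ \varphi\colon\Si D_2S^i\xrightarrow{\ D_2x\ }D_2R\xrightarrow{\ \xi\ }R\longrightarrow\Si X_T. \]
It sends the bottom class $e_i$ to the Pontryagin square of the generator of $H_i(X_T)$. So $p_*\varphi_*e_i$ is the Pontryagin square of the generator of $H_i(QS^i)$. This square is non-zero, since the mod $2$ homology ring of $QS^i$ is a polynomial algebra \cite[Part I, \S4]{CLM76}. By Lemmas~\ref{lem:stable} and~\ref{lem:branch}, the tree $T$ has an infinite branch, a contradiction.
\end{proof}

\end{document}
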